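# $p$-adic finiteness of very irregular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Shafarevich finiteness for very irregular varieties persists for varieties defined only over a $p$-adic field, provided that the cohomology of their abelian covers extends to global Galois representations. No numerical condition on the varieties is needed. We also prove finiteness theorems for Selmer sections of moduli spaces and for families over complex curves. The main new ingredient is a big monodromy theorem for families whose Albanese variety moves.

## 1. Introduction

Krämer and Maculan [KM] proved the Shafarevich conjecture for very irregular varieties under several numerical hypotheses. We remove these hypotheses, and we show that the varieties need not be defined over a number field: only their cohomology has to be. For this we extend the big monodromy theorem of Javanpeykar, Krämer, Lehn and Maculan [JKLM] to nonconstant abelian schemes.

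### 1.1. The Shafarevich conjecture

Let $K$ be a number field and $\Sigma$ a finite set of finite places. A canonically polarized variety has *good reduction* at a place if it has a smooth proper model there with relatively ample canonical bundle. The Shafarevich conjecture predicts that only finitely many canonically polarized varieties over $K$ with a given Hilbert polynomial have good reduction outside $\Sigma$.

Faltings [Fal] proved this for curves, together with its analogue for abelian varieties. Lawrence and Venkatesh [LV] later reproved the Mordell conjecture by means of $p$-adic period maps. Lawrence and Sawin [LS] applied their method to hypersurfaces in abelian varieties, and [KM] treats the following class.

**Definition.** A smooth projective variety of positive dimension in characteristic zero is *very irregular* if, over an algebraic closure, it embeds in its Albanese variety with nonzero ample normal bundle.

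Examples are curves of genus at least $2$ and smooth complete intersections of ample divisors in abelian varieties. In dimension $d$, the result of [KM] requires $h^0(\Omega^1)\ge 2d+2$, an inequality between Euler characteristics, and the exclusion of certain values of $\chi_{\rm top}$. Further complete intersections are treated in [Lu], and [KM25] allows unramified Albanese maps under similar numerical conditions. All these works apply the method inside a fixed abelian variety, and rely on Faltings' theorem when the Albanese variety is not given in advance.

The Shafarevich conjecture belongs to the circle of the conjectures of Lang and Vojta. These are the subject of the very recent preprint [O], which we have not examined and do not use. They concern algebraic points. Betts and Stix [BS] discovered that on curves the Lawrence–Venkatesh method gives more: it controls $p$-adic points that come from global Galois sections, although such points are not known to be algebraic. We prove a statement of this kind for the whole moduli space of very irregular varieties.

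### 1.2. Intrinsic results

Fix a place $v$ of $K$ above a prime $p$ and a decomposition group $G_v\subset G_K$. As in [BS], we call $v$ *self-conjugate* if its restriction to every CM subfield of $K$ is fixed by complex conjugation. There are infinitely many such places. If $K$ has no CM subfield, every finite place is self-conjugate.

Let $X$ be canonically polarized of dimension $d$ over a field $k$ of characteristic zero. Put $A=\operatorname{Alb}(X)$ and $\nu=\deg c_1(\omega_X)^d$. The zero-cycles $\nu[x]-c_1(\omega_X)^d$ define a canonical morphism $X\to A$. For a prime $r$, let $X_r\to X$ be the pullback of $[r]\colon A\to A$, and put
$$\Delta_r(X)=A[r](\bar k),\qquad V_r(X)=\mathrm H^d_{\text{ét}}(X_{r,\bar k},\mathbb Q_p).$$
Then $V_r(X)$ is a representation of $\Delta_r(X)\rtimes G_k$.

**Definition.** A canonically polarized variety $X$ over $K_v$ is *$\Sigma$-global* if, for every prime $r\nmid p\nu$, the actions of $G_v$ on $\Delta_r(X)$ and $V_r(X)$ extend to compatible continuous actions of $G_K$ such that:

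- both actions are unramified at all places $u\notin\Sigma$ with $u\nmid pr$;
- at each such place, the characteristic polynomial of geometric Frobenius on $V_r(X)$ has integer coefficients and roots of absolute value $|\mathbb F_u|^{d/2}$;
- $V_r(X)$ is de Rham at all places above $p$.

A variety over $K$ with good reduction outside $\Sigma$ becomes $\Sigma$-global over $K_v$. For curves our result is the following.

**Theorem A.** *Let $g\ge2$ and let $v$ be self-conjugate. Up to isomorphism, only finitely many $\Sigma$-global curves of genus $g$ over $K_v$ have good reduction.*

In arbitrary dimension we prove:

**Theorem B.** *Fix $P\in\mathbb Q[z]$. There is an integer $p_0$, depending only on $P$, with the following property. If $v$ is self-conjugate and $p>p_0$, then up to isomorphism only finitely many $\Sigma$-global very irregular varieties over $K_v$ have Hilbert polynomial $P$ and good reduction.*

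This contains theorems A and B of [KM], without their numerical hypotheses.

**Corollary.** *Up to $K$-isomorphism, only finitely many very irregular varieties over $K$ have a given Hilbert polynomial and good reduction outside $\Sigma$. For surfaces it suffices to fix $c_2$.*

The proof does not use the Shafarevich conjecture for abelian varieties. In particular, it proves the Shafarevich conjecture for curves by the Lawrence–Venkatesh method.

### 1.3. Galois sections and function fields

Let $\mathcal H$ be a separated scheme of finite type over $\mathcal O_{K,\Sigma}$ with smooth geometrically connected generic fiber $H$. A section of $\pi_1^{\text{ét}}(H)\to G_K$ is *Selmer* if at each finite place $u$ it is conjugate to the section given by a point $x_u\in H(K_u)$, with $x_u\in\mathcal H(\mathcal O_u)$ for $u\notin\Sigma$.

**Theorem C.** *Suppose that $\mathcal H$ carries a smooth projective family whose fibers over $H$ are very irregular, and that the moduli map on $H$ is quasi-finite. Let $v$ be self-conjugate, and suppose that $v\notin\Sigma$ or that $H$ is proper. Then only finitely many points $x_v\in H(K_v)$ arise from Selmer sections.*

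This applies to moduli spaces of curves with level structure and to their smooth subvarieties. The corresponding theorem of [BS] concerns a one-dimensional $H$. Our monodromy theorem also gives a version of the Arakelov–Parshin theorem.

**Theorem D.** *Over a smooth connected complex curve there are, up to isomorphism, only finitely many nonisotrivial families of canonically polarized varieties with a given Hilbert polynomial and very irregular general fiber.*

### 1.4. Big monodromy

Let $S$ be a smooth connected complex variety and $\mathcal A\to S$ an abelian scheme. Let $\mathcal X\subset\mathcal A$ be a subvariety that is smooth over $S$ with connected fibers of dimension $d>0$. Write $X\subset A$ for the fibers over a very general point $o$.

Put $\Pi(A)=\operatorname{Hom}(\pi_1(A),\mathbb C^\times)$, and let $L_\chi$ be the local system of $\chi\in\Pi(A)$. For torsion $\chi$, the space $V_\chi=\mathrm H^d(X,L_\chi)$ is a fiber of a local system on a finite étale cover of $S$. Its connected algebraic monodromy group does not depend on the cover.

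For $\chi$ such that the cohomology vanishes in the other degrees, let $G^*_\chi\subset\operatorname{GL}(V_\chi)$ be the derived group of the identity component of the Tannaka group of $X$ (see §4.1). We call $X$ *nondivisible* if its stabilizer in $A$ is trivial. A property holds for *most* torsion $n$-tuples if it holds outside finitely many torsion translates of subgroups $\Pi(A^n/B)$, where $B\subset A^n$ is a nonzero abelian subvariety.

**Big Monodromy Criterion.** *Suppose that $X$ is nondivisible, that $X-X$ generates $A$, and that $G^*_\chi$ is simple. Suppose also that either*

1. *$\mathcal A$ is constant and $\mathcal X$ is not constant up to translation, or*
2. *$\mathcal A$ is not isotrivial.*

*Then for every $n$ and most torsion $n$-tuples, the connected monodromy group of $V_{\chi_1}\oplus\dots\oplus V_{\chi_n}$ is $G^*_{\chi_1}\times\dots\times G^*_{\chi_n}$.*

Case (1) is [JKLM, th. 4.10], which builds on [LS]. Case (2) is proved here. Monodromy of abelian covers over the full moduli space of curves was studied by Looijenga [Loo]; the criterion applies to every nonisotrivial family of curves of genus at least $2$.

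### 1.5. Nondensity of global points

Theorems A, B and C follow from the next result, which allows any type of reduction.

**Theorem E.** *Let $v$ be self-conjugate and let $S$ be a smooth geometrically connected variety over $K_v$. Let $\mathcal X\to S$ be a nonisotrivial family of canonically polarized varieties with very irregular general fiber. For any compact subset $\Omega\subset S(K_v)$, the points $s\in\Omega$ with $\Sigma$-global fiber are not Zariski dense in $S$.*

### 1.6. Comparison with previous approaches

The Albanese variety of a $\Sigma$-global variety is not known to be defined over a number field, so we have to let it move. The fundamental group of $S$ then permutes the characters, and the $V_\chi$ no longer form a family of representations of a single group as they do in [LS, JKLM]. We replace this family by the Gauss–Manin connection along the isomonodromy foliation. A growth estimate at infinity and the Fourier–Mukai transform show that its flat subbundles are stable under $G^*_\chi$. The Hodge filtration then lets us specialize to torsion characters.

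On the arithmetic side, the use of long Frobenius orbits of characters comes from [LS], and the treatment of bad reduction comes from [BS]. Unlike [LS, KM], we cannot assume that the global Galois group normalizes the monodromy group. Lemma 5.2 makes this unnecessary, and it also removes the inequality on Euler characteristics.

Some restrictions remain. Without good reduction we obtain finiteness only on compact sets (proposition 2.1). We do not treat places that are not self-conjugate, and we do not prove that $\Sigma$-global varieties descend to number fields. The bound $p_0$ is needed only for boundedness in characteristic $p$.

**Conventions.** Canonically polarized varieties are smooth, projective and geometrically connected. Their Hilbert polynomial is that of the canonical bundle, and their families are smooth and projective. An algebraic group is *simple* if its Lie algebra is.

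## 2. Proof of theorems A, B and C

In this section we assume theorem E and take $v$ self-conjugate.

**Proposition 2.1.** *Let $\mathcal X\to H$ be a family of canonically polarized varieties over a $K_v$-variety, and let $\Omega\subset H(K_v)$ be compact. The very irregular $\Sigma$-global fibers over $\Omega$ fall into finitely many isomorphism classes.*

*Proof.* Let $Z$ be an irreducible component of the Zariski closure of the points in question, and let $S\to Z$ be a resolution. The preimage of $\Omega$ in $S(K_v)$ is compact and contains a Zariski dense set of points with very irregular $\Sigma$-global fiber. Very irregularity is an open condition, so by theorem E the family over $S$ is isotrivial.

Hence there are finitely many classes over $\bar K_v$. Each has finitely many forms over $K_v$, since its automorphism group is finite and $K_v$ has finitely many extensions of each degree. ∎

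The next lemma avoids an appeal to Matsusaka's theorem in positive characteristic.

**Lemma 2.2.** *Given $P$, there are $p_0$ and $m$ with the following property. Let $\mathcal X$ be a family of canonically polarized varieties with Hilbert polynomial $P$ over the ring of integers $R$ of a $p$-adic field, where $p>p_0$. Then $\omega_{\mathcal X}^{\otimes m}$ is relatively very ample and has no higher cohomology on the fibers.*

*Proof.* In characteristic zero, the varieties in question are fibers of a family over a $\mathbb Q$-variety $T$. By Noetherian induction we may assume $T$ integral and shrink it. We may also replace $T$ and $R$ by finite covers.

By weak semistable reduction [AK], we may assume that $T$ is open in a smooth projective variety $\bar T$ carrying a weakly semistable model $\mathcal W\to\bar T$ of the family. By [Kar, BCHM], its relative canonical model $\mathcal Y\to\bar T$ is flat and projective with geometrically reduced fibers. Choose $a$ such that $\mathcal O(1)=\omega^{[a]}_{\mathcal Y/\bar T}$ is relatively very ample.

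Sections of $\mathcal O(1)$ over open subsets of $\bar T$ pull back to regular relative $a$-canonical forms on $\mathcal W$. Since $\mathcal W\to\bar T$ is toroidal, they are locally linear combinations, with regular coefficients, of products of forms $\mathrm d\log x_1\wedge\dots\wedge\mathrm d\log x_d$, where the $x_i$ are invertible off the boundary. Spread all this out over $\mathbb Z[1/p_0!]$.

The generic fiber of $\mathcal X$ gives a point of $T$, which extends to $t\in\bar T(R)$. The local ring of $\mathcal X$ at the generic point of its special fiber maps to $\mathcal W$, by properness. A uniformizer of $R$ is a uniformizer of this ring, so the relative logarithmic differential of any nonzero rational function is regular there. Thus the sections generating $\mathcal O(1)$ are regular on $\mathcal X$.

Conversely, $\mathcal Y_t$ is normal, and it is smooth at the generic points of its special fiber. Pluricanonical forms on the smooth proper model $\mathcal X$ are regular at these points. So $\mathrm H^0(\mathcal Y_t,\mathcal O(j))=\mathrm H^0(\mathcal X,\omega_{\mathcal X}^{\otimes aj})$ for large $j$, and $\mathcal X\simeq\mathcal Y_t$. All the special fibers therefore belong to finitely many families of finite type, and Serre's theorems give $m$. ∎

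*Proof of theorems A and B.* By lemma 2.2, the varieties in theorem B give $\mathcal O_v$-points of the Hilbert scheme of smooth $m$-canonically embedded varieties. These points form a compact set, so proposition 2.1 applies. For curves, $m=3$ works for every $p$. ∎

For the remaining statements, suppose that $X$ has a smooth projective model at a place $u\nmid pr$. Then $\operatorname{Alb}(X)$ has good reduction by the Néron–Ogg–Shafarevich criterion, and the morphism $X\to\operatorname{Alb}(X)$ extends to the models. Hence $X_r$ has a smooth projective model, and the first two conditions in the definition of $\Sigma$-global hold at $u$ by the Weil conjectures. At places above $p$, the cohomology of any smooth projective variety is de Rham.

*Proof of the corollary.* Choose a self-conjugate $v\notin\Sigma$ with $p>p_0$. By the preceding remarks and theorem B, there are finitely many classes over $\bar K$. Each has finitely many $K$-forms with good reduction outside $\Sigma$ [Jav, lemma 4.1]. For surfaces, $c_2$ leaves finitely many Hilbert polynomials by the Bogomolov–Miyaoka–Yau inequality. ∎

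*Proof of theorem C.* The groups $\Delta_r$ and the spaces $V_r$ form étale local systems on $H$. Pulling them back along a Selmer section shows that the fiber over $x_v$ is $\Sigma$-global. Now apply proposition 2.1 to the compact set $\mathcal H(\mathcal O_v)$ or $H(K_v)$. ∎

## 3. Flat lines in twisted cohomology

### 3.1. The isomonodromy connection

Let $\mathcal A\to S$ be an abelian scheme over a smooth connected complex variety. Let $E=\mathcal A^\natural$ be the moduli space of line bundles with integrable connection on its fibers. It is a torsor over $\mathcal A^\vee$ under the bundle of invariant one-forms on $\mathcal A$. Monodromy identifies $E_s$ with $\Pi(\mathcal A_s)$ as a complex manifold, and the loci of constant monodromy are the leaves of a foliation transversal to the fibers.

Let $\mathcal P$ be the universal line bundle with connection on $\mathcal A\times_SE$, rigidified along the zero section of $\mathcal A$. Its multivalued horizontal sections with value $1$ at the origin extend the connection to the preimages of the leaves. The foliation and this extension are algebraic, since rigidified line bundles with connection are crystals; see [MM] and [Sim, §8].

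Let $\mathcal Y\to S$ be smooth and projective, with an $S$-morphism $h\colon\mathcal Y\to\mathcal A$. Relative de Rham cohomology with coefficients in $h^*\mathcal P$, summed over all degrees, is a coherent sheaf $\mathcal H(\mathcal Y)$ on $E$. A vector field $\partial$ on $S$ lifts to $E$ along the foliation and acts on $\mathcal H(\mathcal Y)$ by the Gauss–Manin connection.

Put $k=\mathbb C(E)$ and $k_0=\mathbb C(\mathcal A^\vee)$, and let $H(\mathcal Y)$ be the generic stalk of $\mathcal H(\mathcal Y)$. A $k$-subspace of $H(\mathcal Y)$ is *flat* if it is stable under all derivations $\partial$ of $\mathbb C(S)$ over $\mathbb C$.

### 3.2. Growth at infinity

A generic trivialization of $E\to\mathcal A^\vee$ identifies $k$ with the field of rational functions over $k_0$ in the coordinates of a one-form $\omega$. Let $\deg$ denote the total degree in $\omega$; it does not depend on the trivialization. Let
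$$\kappa_\partial\colon \mathrm H^0(\Omega^1)\longrightarrow \mathrm H^1(\mathcal O)=\operatorname{Lie}\mathcal A^\vee$$
be the Kodaira–Spencer map of $\mathcal A$.

**Lemma 3.1.**

1. *We have $\deg\partial u\le\deg u+1$ for $u\in k$. For $u\in k_0$, the function $\partial u$ is a polynomial in $\omega$ of degree at most $1$. Up to sign, its linear part is the derivative of $u$ along $\kappa_\partial(\omega)$.*
2. *If $\partial\xi=\lambda\xi$ with $0\ne\xi\in H(\mathcal Y)$ and $\lambda\in k$, then $\deg\lambda\le1$.*

*Proof.* (1) Locally on $S$, split the Hodge filtration of $\mathrm H^1_{\rm dR}$ holomorphically. The fiberwise universal cover of $E$ then has coordinates $(\eta,\omega)\in\mathrm H^1(\mathcal O)\oplus\mathrm H^0(\Omega^1)$, and the leaves are the flat sections. So $\partial\eta$ and $\partial\omega$ are linear in $(\eta,\omega)$, and the $\omega$-part of $\partial\eta$ is $\pm\kappa_\partial(\omega)$. An algebraic fiber coordinate differs from $\omega$ by a holomorphic function of $(s,\eta)$. This proves (1).

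(2) In these coordinates, and in a frame of $\mathcal P$ coming from $\mathcal A\times_S\mathcal A^\vee$, the normalized horizontal section has the form
$$u(s,\eta,x)\exp\Big(-\int_0^x\omega\Big).$$
Its logarithmic derivatives along the preimages of the leaves are polynomials of degree at most $1$ in $\omega$. Hence so are the coefficients of the extended connection on $\mathcal P$.

Compute $H(\mathcal Y)$ by the Čech–de Rham complex of an affine cover of the generic fiber of $\mathcal Y$. Its underlying vector space is $C_0\otimes_{k_0}k$, where $C_0$ is the space of cochains over $k_0$. Define the degree of a cochain as the largest degree of its coordinates in a basis of $C_0$. The Gauss–Manin operator is built from Lie derivatives along local lifts of $\partial$, contractions with their differences, and the connection coefficients above. It therefore raises degrees by at most $1$.

By Poincaré duality there is a class $\xi'$ for the dual connection with $\langle\xi,\xi'\rangle\neq0$. Pairing with $\xi'$ is cup product with a fixed cocycle followed by a trace map independent of $\omega$, so it raises degrees by a bounded amount. Thus
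$$\deg\langle\partial^j\xi,\xi'\rangle\le j+O(1).$$
On the other hand, $\partial^j\xi=\lambda_j\xi$ with $\lambda_{j+1}=\partial\lambda_j+\lambda\lambda_j$. If $\deg\lambda\ge2$, then (1) gives $\deg\lambda_j=j\deg\lambda$, a contradiction. ∎

Let $\mathcal B$ be the smallest abelian subvariety of the generic fiber of $\mathcal A^\vee$ whose Lie algebra contains the images of all the $\kappa_\partial$. It is nonzero exactly when $\mathcal A$ is not isotrivial. After shrinking $S$, its dual defines a quotient with connected kernel,
$$\pi\colon\mathcal A\longrightarrow\mathcal A'=\mathcal B^\vee .$$

Let $\ell\subset H(\mathcal Y)$ be a flat line. On the generic fiber of $E$, its saturation in the reflexive hull of $\mathcal H(\mathcal Y)$ is a line bundle stable under all $\partial$. Since $E\to\mathcal A^\vee$ is an affine bundle, this line bundle is the pullback of a line bundle $\mathcal L$ on the generic fiber of $\mathcal A^\vee$.

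**Lemma 3.2.** *The homomorphism $\phi_{\mathcal L}\colon y\mapsto t_y^*\mathcal L\otimes\mathcal L^{-1}$ vanishes on $\mathcal B$.*

*Proof.* Choose local frames $\xi_\alpha$ of $\mathcal L$, with $\xi_\alpha=u_{\alpha\beta}\xi_\beta$. We have $\partial\xi_\alpha=\lambda_\alpha\xi_\alpha$, where $\lambda_\alpha$ is a polynomial in $\omega$ with regular coefficients. Its degree is at most $1$ by lemma 3.1.

Take linear parts in the identity $\lambda_\alpha-\lambda_\beta=\partial u_{\alpha\beta}/u_{\alpha\beta}$. This shows that the contraction of the cocycle $\mathrm d\log u_{\alpha\beta}$ with $\kappa_\partial(\omega)$ is a coboundary. The class of this contraction is $\pm\mathrm d\phi_{\mathcal L}(\kappa_\partial(\omega))$. Hence $\operatorname{Lie}\ker\phi_{\mathcal L}$ contains the images of all the $\kappa_\partial$. ∎

### 3.3. The Fourier–Mukai transform

For a perverse sheaf $Q$ on a complex abelian variety $A$, let $\operatorname{FM}(Q)$ be the Fourier–Mukai transform of the associated $\mathcal D$-module. It is a complex of coherent sheaves on $A^\natural$ with derived fibers $\mathrm H^\bullet(A,Q\otimes L_\chi)$. We use the following facts from [Lau, Rot] and [Sch, §§2–5].

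- The transform is fully faithful, and it turns direct image to a quotient of $A$ into restriction. The transforms of the skyscraper sheaves $\delta_a$ are the pullbacks of the elements of $\operatorname{Pic}^0(A^\vee)$.
- Outside a Zariski closed subset of codimension at least $2$, the complex $\operatorname{FM}(Q)$ is a vector bundle in degree $0$, of rank $\chi(A,Q)$. This is *generic vanishing*.
- For simple $Q$, the complex $\operatorname{FM}(Q)$ has no cohomology sheaves in negative degrees, and $\mathcal H^0\operatorname{FM}(Q)$ is reflexive.
- A simple $Q$ with $\chi(A,Q)=0$, called *negligible*, is a twist of a pullback from a quotient of smaller dimension.

Every regular function on $A^\natural$ is constant, so no proper algebraic subgroup of $A^\natural$ surjects onto $A^\vee$. In particular, the torsion points are Zariski dense in $A^\natural$.

**Proposition 3.3.** *Let $\ell\subset H(\mathcal Y)$ be a flat line and let $o\in S$ be general. Decompose $\mathrm Rh_{o*}\mathbb C$ into shifted simple perverse sheaves $Q$ on $A=\mathcal A_o$. For $\chi$ in a dense Zariski open subset of $A^\natural$, the line $\ell_\chi$ lies in the sum of the spaces $\mathrm H^0(A,Q\otimes L_\chi)$ for which $Q$ is supported on a fiber of $\pi$.*

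*Proof.* Let $Q$ be a summand not supported on a fiber. Outside a subset of codimension at least $2$, the line $\ell$ gives a map of vector bundles $\mathcal L_o\to\operatorname{FM}(Q)$. Suppose that this map is nonzero.

Write $A'=\mathcal A'_o$. By lemma 3.2 and the symmetry of $\phi_{\mathcal L}$, all translates of $\mathcal L_o$ restrict to the same element of $\operatorname{Pic}^0(\mathcal B_o)$. So there is a point $a\in A'$ such that $\mathcal L_o$ restricts to $\operatorname{FM}(\delta_a)$ on every coset of $A'^\natural$ in $A^\natural$.

Choose a general torsion character $\psi$. On its coset we obtain a nonzero map
$$\operatorname{FM}(\delta_a)\longrightarrow\operatorname{FM}\big(\mathrm R\pi_*(Q\otimes L_\psi)\big),$$
again defined outside codimension $2$. By the decomposition theorem, $\mathrm R\pi_*(Q\otimes L_\psi)$ is a sum of shifted simple perverse sheaves. The map has a nonzero component in $\operatorname{FM}(R)$ for some unshifted summand $R$. By reflexivity, this component extends to a morphism $\operatorname{FM}(\delta_a)\to\operatorname{FM}(R)$ on all of $A'^\natural$. Full faithfulness gives $R\simeq\delta_a$, and therefore
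$$\mathrm H^0(\pi^{-1}(a),Q\otimes L_\psi)\ne0 .$$
But $Q$ is simple and not supported on $\pi^{-1}(a)$, so its restriction to this fiber lies in perverse degrees $\le-1$. For general $\psi$, this contradicts generic vanishing on the fiber. ∎

## 4. Proof of the Big Monodromy Criterion and of theorem D

### 4.1. Tannaka groups

Let $X\subset A$ be smooth, connected and nondivisible, of dimension $d>0$. Under convolution and modulo negligible objects, $\mathbb C_X[d]$ generates a semisimple Tannaka category; see [KW] and [JKLM, §3]. Suppose that $\mathrm H^i(X,L_\chi)=0$ for $i\ne d$. Then $Q\mapsto\mathrm H^0(A,Q\otimes L_\chi)$ is a fiber functor, with Tannaka group $G_\chi\subset\operatorname{GL}(V_\chi)$. The irreducible summands of $V_\chi^{\otimes m}$ correspond to the nonnegligible simple summands of the direct image of $\mathbb C$ under the sum map $X^m\to A$.

The group $G^*_\chi$ acts irreducibly on $V_\chi$ [JKLM, cor. 5.15]. It is simple if $\dim A\ge3$, the normal bundle is ample, and $X$ is not a product [JKLM, th. A].

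For torsion $\chi$, let $\mu\in\operatorname{End}V_\chi$ act by $j-d/2$ on the part of Hodge type $(j,d-j)$. This part has dimension $|\chi(X,\Omega^j_X)|$ [KM, prop. C.3], so $\mu$ has trace zero. Moreover $\mu\ne0$, since $\chi(X,\omega_X)>0$ by [EL, th. 3].

**Lemma 4.1.** *Suppose that $X-X$ generates $A$ and that $G^*_\chi$ is simple. Let $\pi\colon A\to A'$ be a nonzero quotient. If a simple object $Q$ of the Tannaka category is supported on a fiber of $\pi$, then $G^*_\chi$ acts trivially on the corresponding representation $W$.*

*Proof.* Suppose not, and let $\bar G$ be the image of $G_\chi$ in $\operatorname{PGL}(V_\chi)$. The kernel of the action of $\bar G$ on $\operatorname{End}W$ is finite and normal. It centralizes $G^*_\chi$, so it is trivial by Schur's lemma. Thus $\operatorname{End}W$ generates all representations of $\bar G$, including $\operatorname{End}V_\chi$. It follows that all nonnegligible summands of the direct image of $\mathbb C$ under the difference map $X\times X\to A$ are supported on $\ker\pi$.

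A general one-form $\omega$ on $A$ restricts to a form on $X$ with a finite nonempty set of zeros $x_i$. Its pullback under the difference map has the isolated zeros $(x_i,x_j)$. Hence the direct image has nonzero vanishing cycles at $x_i-x_j$ in the direction $\omega$. Negligible summands do not contribute, because their characteristic varieties involve only forms pulled back from smaller quotients. So $\pi(x_i)=\pi(x_j)$ for all $i,j$.

This says that the map from the projective conormal variety of $X$ to $A'$ factors rationally through the Gauss map to projective space. It is therefore constant, and $X$ lies in a fiber of $\pi$, a contradiction. ∎

### 4.2. Proof of the criterion

We treat case (2). Consider torsion tuples $\underline\chi$ such that $\mathrm H^i(X,L_{\chi_j})=0$ for all $j$ and all $i\neq d$. Put $G=\prod_j G^*_{\chi_j}$, and let $M$ be the connected monodromy group of $\bigoplus_j V_{\chi_j}$. By Deligne's theorems, $M$ is semisimple and normalized by $\mu$.

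*Step 1: we have $M\subset G$ and $\mu\in\operatorname{Lie}G$.* Since $o$ is very general, the isotypic components of the direct images under $X^m\to A$ extend over étale neighborhoods of $o$. They also underlie complex Hodge modules; compare [KLM]. Hence $M$ and $\mu$ preserve the isotypic components of all $V_{\chi_j}^{\otimes m}$.

In particular, they preserve the spaces of $G^*_{\chi_j}$-invariant tensors, so they normalize $G^*_{\chi_j}$. The identity component of this normalizer is the product of $G^*_{\chi_j}$ with the scalars. The claim follows because $M$ is semisimple and $\mu$ has trace zero on each summand.

*Step 2: we have $M=G$ outside a proper Zariski closed subset of $(A^\natural)^n$.* Apply section 3 to the fiber power $\mathcal A^n$, for which the relevant quotient is $\pi^n$. Let $V_j$ be the generic twisted cohomology of $\mathcal X$ for the $j$-th character, with its Hodge filtration $F$. Consider the Plücker line
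$$\mathfrak l=\bigotimes_{i,j}\det F^iV_j\ \subset\ \bigotimes_jV_j^{\otimes m},$$
and let $U$ be the smallest flat subspace containing $\mathfrak l^{\otimes2}$. By the Künneth formula, $\det U$ is a flat line in $H(\mathcal Y)$ for a product of sum maps $\mathcal Y=(\mathcal X^{m'})^n\to\mathcal A^n$.

On a dense Zariski open set, these spaces extend to vector bundles, the Hodge filtration commutes with base change, and $U$ is spanned at each point by the iterated derivatives of a generator of $\mathfrak l^{\otimes2}$. Take a torsion tuple $\underline\chi$ over $o$ in this set and in the open set given by proposition 3.3.

The simple summands for $\mathcal Y$ are exterior products $Q_1\boxtimes\dots\boxtimes Q_n$. If such a product is supported on a fiber of $\pi^n$, then each $Q_j$ is supported on a fiber of $\pi$. By proposition 3.3 and lemma 4.1, the group $G$ fixes $\det U_{\underline\chi}$. Hence it preserves $U_{\underline\chi}$.

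The leaf through $\underline\chi$ is a finite étale cover of $S$, and $U_{\underline\chi}$ is the span of the parallel transports of $\mathfrak l^{\otimes2}$ along it. The Zariski closure of the image of the period map is the projective orbit $M\cdot F$ [KM, prop. 9.5]. So $\mathfrak l_{\underline\chi}$ is a highest weight line for $M$, and $U_{\underline\chi}$ is the span of $M\cdot\mathfrak l_{\underline\chi}^{\otimes2}$. By Kostant's description of highest weight orbits by quadrics [Lic], any line whose square lies in this span belongs to $M\cdot\mathfrak l_{\underline\chi}$. Therefore $G\cdot F=M\cdot F$.

Grade $\operatorname{Lie}M\subset\operatorname{Lie}G$ by $\operatorname{ad}\mu$. The equality of orbits shows that their negative parts coincide. By the symmetry of gradings of semisimple Lie algebras, their positive parts coincide as well. These parts generate an ideal of $\operatorname{Lie}G$, which contains every simple factor because $\mu$ is nonzero on each. Thus $M=G$.

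*Step 3: the shape of the exceptional set.* Let $Z$ be the set of torsion tuples for which the vanishing fails or $\dim M<\dim G$. By step 2 it is not Zariski dense in $(A^\natural)^n$. It is stable under Galois conjugation of the values of the characters.

By [Lr], the Zariski closure of $Z$ in the torus $\Pi(A)^n$ is a finite union of torsion cosets. By equidistribution of Galois orbits [Bil], $Z$ is dense for the classical topology in the unitary part of each coset. The Zariski closures of these unitary parts in $(A^\natural)^n$ are therefore torsion cosets of proper connected algebraic subgroups. Such subgroups map to proper abelian subvarieties of $(A^\vee)^n$. Hence most torsion tuples lie outside $Z$. ∎

### 4.3. Very irregular families

Let $\mathcal X\to S$ be a nonisotrivial family of canonically polarized varieties over a smooth connected complex variety, with very irregular general fiber. Fix a polarization of its Albanese scheme. For $s\in S$ and a character $\chi$ of $\Delta=\Delta_r(\mathcal X_s)$, now let $V_\chi$ denote the $\chi$-eigenspace of $\mathrm H^d(\mathcal X_{s,r},\mathbb C)$. Let $M_\chi$ be its connected monodromy group.

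**Corollary 4.2.** *There is an integer $c$ such that, for all large primes $r$ and all $s$, there are subspaces $\Theta_1,\dots,\Theta_c\subset\Delta^2$, none of them totally isotropic for the product of the Weil pairings, with the following property. If $\chi\boxtimes\chi'$ is nontrivial on every $\Theta_i$, then:*

1. *the connected monodromy group of $V_\chi\oplus V_{\chi'}$ is $M_\chi\times M_{\chi'}$;*
2. *the operator $\mu$ is a nonzero element of $\operatorname{Lie}M_\chi$ contained in no proper ideal, and likewise for $\chi'$.*

We call such a pair $(\chi,\chi')$ *good*.

*Proof.* By parallel transport it suffices to treat one point $s$. Connected monodromy groups are unchanged by dominant étale base change. So we may assume that $\mathcal X$ is embedded in its Albanese scheme $\mathcal A$ with constant finite stabilizer, and that $\mathcal A$ is constant if it is isotrivial. Let $\bar{\mathcal X}\subset\bar{\mathcal A}$ be the quotient by the stabilizer.

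The family $\bar{\mathcal X}$ is nonisotrivial, and its fibers are nondivisible with ample normal bundle. They are not products: their Albanese variety is isogenous to the ambient one, so a product structure would split the normal bundle into pullbacks from the two factors. Hence $G^*$ is simple by §4.1. When $\dim A=2$, the fibers are curves of genus $2$, and irreducibility in rank $2$ gives $G^*=\operatorname{SL}_2$.

Apply the criterion to $\bar{\mathcal X}$ with $n=2$. For $r\nmid\nu$, the space $V_\chi$ is the sum of the twisted cohomology groups of $\bar X$ over the lifts of $\chi^{\pm\nu}$ to $\Pi(\bar A)$, for a fixed choice of sign. The exceptional pairs map into finitely many torsion translates of subgroups $\Pi(A^2/B_i)$. For large $r$, an $r$-torsion point of such a translate is trivial on $\Theta_i=B_i[r]$, and the Weil pairing is nondegenerate on $\Theta_i$.

For a good pair, $\operatorname{Lie}M_\chi$ is a subalgebra of a product of copies of $\operatorname{Lie}G^*$ that surjects onto each copy. Each of its simple ideals maps isomorphically to one of the copies, and the criterion makes these independent of the copies attached to $\chi'$. This gives (1). Such a subalgebra is its own normalizer in the product, so it contains $\mu$. Since $\mu$ is nonzero in each copy, (2) follows. ∎

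### 4.4. Proof of theorem D

Let $C$ be the curve. By [KL], families over $C$ with a given Hilbert polynomial fall into finitely many deformation types. We claim that, for a family as in the theorem, the map from $C$ to the coarse moduli space does not change under deformation.

Otherwise there is a family over $C\times T$, with $T$ a smooth curve, such that both slices through a general point are nonisotrivial and have very irregular general fiber. For large $r$, some pair $(\chi,\chi')$ is good for both slices. The local system $V_\chi$ is defined on a product of finite étale covers of $C$ and $T$, so the monodromy Lie algebras of the two slices commute. They are semisimple and both contain $\mu\ne0$, which is impossible.

Thus there are finitely many moduli maps. For two families with the same moduli map, the scheme of isomorphisms is finite, unramified and surjective over $C$. So they become isomorphic over a finite étale cover of bounded degree. There are finitely many such covers and, since automorphism groups are finite, finitely many descent data. ∎

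## 5. The Lawrence–Venkatesh method: Proof of theorem E

### 5.1. Two lemmas on weights

For a subspace $W$ of a vector space with a decreasing filtration $F$, define its *excess* by
$$\operatorname{ex}(W,F)=\sum_j(j-d/2)\dim\operatorname{gr}^j_FW\ \in\ \tfrac12\mathbb Z .$$
The first lemma is from [LV, §2.4] and [BS]; we recall the argument.

**Lemma 5.1.** *Let $X$ be $\Sigma$-global and let $W\subset V_r(X)$ be stable under $G_K$. Then the de Rham realization of $W$ at $v$ has excess zero.*

*Proof.* The character $\det W$ comes from an algebraic Hecke character of weight $d\dim W$. Its Hodge–Tate weight at an embedding of $K$ depends only on the restriction of that embedding to the largest CM subfield, and is constant if there is no such subfield. The weights at complex conjugate embeddings add up to $d\dim W$. Since $\det W$ is $\mathbb Q_p$-valued, all embeddings inducing $v$ have the same weight. As $v$ is self-conjugate, this weight is $\frac d2\dim W$. ∎

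**Lemma 5.2.** *Let $M\subset\operatorname{GL}(D)$ be connected and semisimple, over an algebraically closed field of characteristic zero. Let $F$ be the filtration defined by the grading $\mu+d/2$, where $\mu\in\operatorname{Lie}M$ lies in no proper ideal. If a subspace $W\subset D$ is $M$-stable, then its excess is zero on the whole orbit $M\cdot F$. Otherwise its excess is negative on a dense open subset of the orbit.*

*Proof.* The first assertion holds because $\mu$ has trace zero in every representation of $M$.

The excess is upper semicontinuous. So if the second assertion fails, then $\operatorname{ex}(W,gF)\ge0$ for all $g\in M$. This excess is the filtration degree of the line $g^{-1}\det W\subset\bigwedge^{\dim W}D$ for the filtration defined by $\mu$. Hence $\mu$ has only nonnegative eigenvalues on the subrepresentation generated by $\det W$. Having trace zero, it acts trivially there. The kernel of this subrepresentation is then an ideal containing $\mu$, so $M$ fixes $\det W$ and preserves $W$. ∎

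### 5.2. Choice of the cover

We return to theorem E and identify $\bar K_v$ with $\mathbb C$. Let $c$ be as in corollary 4.2, and let $e$ bound the dimension of the $d$-th cohomology of all rank one local systems on a fiber. Put
$$\varepsilon=\frac1{1+de^2},\qquad\text{and choose $N$ with}\quad \frac{\varepsilon N}{2(2c+1)}\ge\dim S+2e^2+2 .$$
Let $q=|\mathbb F_v|$. Choose a prime $r\nmid p\nu$, large enough for corollary 4.2, with $r>q^N$ and $r\ge 2cN^2/\varepsilon$. Let $\tau\in G_v$ be a lift of the Frobenius automorphism.

Fix $o\in\Omega$ and put $\Delta=\Delta_r(\mathcal X_o)$. We let $\tau$ act on the characters of $\Delta$ by $\tau\chi=\chi\circ\tau^{-1}$.

**Lemma 5.3.** *There is a set $J$ of at most $c$ positive integers with the following property. For all $\chi$ outside a set of proportion at most $\varepsilon/2$, the pair $(\tau^i\chi,\tau^j\chi)$ is good whenever $0\le i<j<N$ and $j-i\notin J$.*

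*Proof.* The character $\chi\boxtimes\tau^j\chi$ is trivial on $\Theta=\Theta_a$ exactly when $\chi$ is trivial on the image of
$$\Theta\to\Delta,\qquad(b,b')\mapsto b+\tau^{-j}b'.$$
If this map is nonzero, that happens for a proportion at most $1/r$ of the characters.

Suppose that the map is zero for two values $0<j<j'<N$. Then $\tau^{j'-j}$ fixes the second projection of $\Theta$ pointwise. It also multiplies the Weil pairing by $q^{j'-j}\not\equiv1\pmod r$, so this projection is totally isotropic. The first projection is its image under $-\tau^{-j}$, so it is totally isotropic too. Then $\Theta$ is totally isotropic, a contradiction.

Each $\Theta_a$ thus contributes at most one value to $J$. The exceptional proportion is at most $cN^2/r\le\varepsilon/2$. ∎

### 5.3. The period map

Write
$$D=\mathrm H^d_{\rm dR}(\mathcal X_{o,r})\otimes_{K_v}\bar K_v=\bigoplus_\chi D_\chi .$$
Through the Weil–Deligne representation attached to $D_{\rm pst}(V_r(\mathcal X_o))$, the element $\tau$ acts on $D$ by a linear automorphism $\varphi$. This construction is a tensor functor, and on representations with finite image it returns the given action of $\tau$. Applying it to the action of $\mathbb Q_p[\Delta]$ gives
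$$\varphi(D_\chi)=D_{\tau\chi}.$$

By the theorem of Shimizu [Shi], in the form given in [BS, §3], there is a closed polydisc around $o$ with the following property. The Gauss–Manin connection is trivial on it, and for each of its $K_v$-points $s$, parallel transport from $s$ to $o$ is induced by an isomorphism of the modules $D_{\rm pst}$ with their Frobenius, monodromy and Galois actions. After shrinking the polydisc, $\Delta_r(\mathcal X_s)$ is also constant on it as a $G_v$-module. Since $\Omega$ is compact, it suffices to prove nondensity in one such polydisc.

Transporting the Hodge filtration gives the period map
$$\Phi\colon s\longmapsto F_s\in\mathfrak H=M\cdot F_o ,$$
where $M$ is the connected differential Galois group, equal to the connected monodromy group. We use the $p$-adic form of the Bakker–Tsimerman theorem [BT], as stated in [KM, prop. 9.10]:

> If $Z\subset\mathfrak H$ is closed of codimension at least $\dim S$, then no irreducible component of $\Phi^{-1}(Z)$ is Zariski dense in $S$.

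On a closed polydisc there are finitely many components. It is therefore enough to find such a $Z$ containing $F_s$ for all $\Sigma$-global $s$.

### 5.4. Constraints from the global representation

By Hermite's theorem, there are finitely many possible actions of $G_K$ on $\Delta$. By Faltings' elementary finiteness lemma for pure representations [LV, lemma 2.3], the $V_r(\mathcal X_s)$ have finitely many semisimplifications as $G_K$-modules. The same then holds over $\Delta\rtimes G_K$, in which $G_K$ has finite index.

We may thus fix the action on $\Delta$ and the semisimplification $V'$ over $\Delta\rtimes G_K$. Let $D'=\bigoplus_\chi D'_\chi$ be the de Rham realization of $V'$ over $\bar K_v$, with its filtration $F'$ and its operator $\varphi'$.

Let $s$ be a $\Sigma$-global point with these data. Decompose $V_r(\mathcal X_s)$ according to the orbits of $G_K\times\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ on the characters of $\Delta$. In each summand choose a Jordan–Hölder filtration for $\Delta\rtimes G_K$. Passing to de Rham realizations and transporting to $o$, we obtain a flag $W_\chi^\bullet$ of length at most $e$ in each $D_\chi$, with
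$$W^\bullet_{\tau\chi}=\varphi W^\bullet_\chi. \tag{5.1}$$
By exactness of the de Rham functor we also obtain isomorphisms $\iota_\chi\colon\operatorname{gr}^WD_\chi\to D'_\chi$ with
$$\iota_{\tau\chi}\circ\varphi=\varphi'\circ\iota_\chi,\qquad \iota_\chi(\operatorname{gr}^WF_s)=F'. \tag{5.2}$$

Put $x_\chi=\sum_j\operatorname{ex}(W^j_\chi,F_s)$. Lemma 5.1 gives $\sum_\chi x_\chi=0$. We have $x_\chi\le de^2/2$, and every negative $x_\chi$ is at most $-1/2$. Hence $x_\chi\ge0$ for a proportion at least $\varepsilon$ of the characters.

By averaging, there is a character $\chi$ satisfying the conclusion of lemma 5.3 such that $x_{\tau^i\chi}\ge0$ for at least $\varepsilon N/2$ indices $0\le i<N$. Among these indices choose a set $I$ with no difference in $J$ and with
$$|I|\ge\frac{\varepsilon N}{2(2c+1)}\ge\dim S+2e^2+2 .$$
For $i\in I$, put $M_i=M_{\tau^i\chi}$ and let $\mathfrak H_i$ be the $M_i$-orbit of the Hodge filtration on $D_{\tau^i\chi}$. By corollary 4.2, each $\mathfrak H_i$ has positive dimension and $M$ surjects onto every product $M_i\times M_j$ with $i\neq j$. Goursat's lemma for semisimple groups shows that $M$ surjects onto $\prod_{i\in I}M_i$. Hence
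$$\mathfrak H\longrightarrow\prod_{i\in I}\mathfrak H_i \tag{5.3}$$
is a surjective fiber bundle. There are finitely many choices for $(\chi,I)$, so we may fix one.

### 5.5. The dimension count

The pair $(W^\bullet_\chi,\iota_\chi)$ ranges over finitely many varieties of dimension at most $2e^2$. By (5.1) and (5.2), it determines the flag and the isomorphism for every $\tau^i\chi$. Fix such a pair and let $i\in I$. We claim that the component of $F_s$ in $\mathfrak H_i$ is confined to a proper closed subset.

- Suppose that some step of $W^\bullet_{\tau^i\chi}$ is not $M_i$-stable. By corollary 4.2 and lemma 5.2, the total excess of the flag is negative on a dense open subset of $\mathfrak H_i$. The inequality $x_{\tau^i\chi}\ge0$ excludes this subset.
- Suppose that all steps are $M_i$-stable. Then $\operatorname{gr}^WD_{\tau^i\chi}\simeq D_{\tau^i\chi}$ as $M_i$-modules. Since the filtrations in $\mathfrak H_i$ are defined by elements of $\operatorname{Lie}M_i$, the map $F\mapsto\operatorname{gr}^WF$ is injective on $\mathfrak H_i$. So (5.2) leaves at most one point.

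For a fixed pair, the image of $F_s$ under (5.3) thus lies in a closed subset of codimension at least $|I|$. The conditions defining these subsets are constructible in the pair. Their union is therefore constructible of codimension at least
$$|I|-2e^2\ge\dim S .$$
The preimage of its closure in $\mathfrak H$ has the same codimension. Taking the union over the finitely many choices made above gives the subvariety $Z$ required in §5.3. This proves theorem E. ∎
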